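\documentclass[aps,pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\begin{document}
\title{Gaussian counting statistics of an interacting trapped Bose gas below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the statistics of the atom number in an arbitrary region of a three-dimensional, harmonically trapped Bose gas with short-range repulsion. We use the exact canonical Gibbs state, in the Gross-Pitaevskii limit and at any fixed ratio $0<T/T_c<1$. We prove that the fluctuations are Gaussian on the scale $N^{2/3}$. Their variance is given by the inverse Hessian of the Gross-Pitaevskii functional, with an explicit error bound. For the number difference between two halves of the trap this establishes, at every coupling, the leading term that Sinatra, Castin and Li obtained in the Bogoliubov and classical field approximations. In the Thomas-Fermi limit the variance peaks at $T=(5/14)^{1/3}\,T_c$.
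\end{abstract}

\maketitle

\section{Introduction}

Counting the atoms in a part of a quantum gas gives access to its density correlations, and such measurements are now available in cold atom experiments \cite{Esteve}. When a trapped Bose gas is cut in two, the variance of the number difference $N_L-N_R$ has a pronounced peak below the critical temperature $T_c$ \cite{Maussang}. Sinatra, Castin and Li \cite{SCL} traced this peak to the interference of the condensate with the non-condensed field. They solved the ideal gas exactly. For the interacting gas they obtained the variance by combining the Bogoliubov and classical field approximations. Fluctuations in finite cells were also computed within Bogoliubov theory in \cite{Klawunn,Bisset}. These approximations are not controlled near the peak, where about a third of the atoms are outside the condensate.

Several results have since been derived from the many-body Hamiltonian. The natural setting for a dilute trapped gas is the Gross-Pitaevskii (GP) limit, in which the scattering length and the range of the potential are both of order $1/N$. In this limit Deuchert, Seiringer and Yngvason \cite{DSY} found the free energy and the one-body density matrix at $T\sim T_c$ with errors $o(N)$, which is too coarse to give fluctuations. On a torus, central limit theorems are known for the GP ground state \cite{RS,PRV}, and density matrices are known at temperatures of the order of the level spacing \cite{BLN}. The closest result at $T\sim T_c$ is due to Deuchert, Napi\'orkowski and Ruba \cite{DNR}, building on \cite{DNN}. They proved Gaussian counting statistics with the Bogoliubov covariance for a grand canonical gas on a torus. Their potential is of mean-field type, with a range of the order of the system size and a nonnegative Fourier transform, so that pair correlations at short distance play no role.

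Here we prove Gaussian counting statistics at $T\sim T_c$ for the short-range GP interaction, in the trap and in the canonical ensemble. To our knowledge this is the first such theorem in the GP limit. The coupling need not be small and the counting region is arbitrary. In the first part of the paper we bound the fluctuations around the condensate by means of the free energy. In the second part we insert these bounds into two exact equations of motion, which yields the static response and then the counting statistics. This order of argument is borrowed from the theory of log gases and Coulomb gases \cite{Coulomb}. Finally we specialize to $N_L-N_R$.

\section{Interacting gas: model and main result}

We set $\hbar=2m=k_B=1$ and consider $N$ bosons with the Hamiltonian
\be
H=\dG(h_1)+\frac12\iint V(x-y)\,\psi_x^\dagger\psi_y^\dagger\psi_y\psi_x,
\qquad h_1=-\Delta+U,\qquad U=\frac14\sum_{\alpha=1}^3\omega_\alpha^2x_\alpha^2 .
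\ee
Here $\psi_x$ is the field operator, $\psi(u)=\int \bar u(x)\psi_x$, and $\dG(A)$ is the second quantized form of a one-body operator $A$. The potential is $V(x)=N^2v(Nx)$, where $v\ge0$ is bounded, radial, compactly supported and not zero almost everywhere. Its scattering length $a$ is proportional to $1/N$, and we put $g=8\pi a$. The state is $e^{-\beta H}/Z$ on the $N$-particle space, with
\be
\beta^{-1}=T=t\,T_c,\qquad T_c=\Big[\frac{\omega_1\omega_2\omega_3N}{\zeta(3)}\Big]^{1/3},\qquad 0<t<1 .
\ee
Let $N_0=N(1-t^3)$. The coupling $\gamma=gN_0$ does not depend on $N$. We call $\phi$ the positive normalized solution of the GP equation $h\phi=0$, with chemical potential $\mu$, where
\be
h=h_1+\gamma\phi^2-\mu,\qquad \cH=h+2\gamma\phi^2,\qquad Q=1-|\phi\rangle\langle\phi| .
\ee
The observable is $D_s=\dG(s)$, where $s(x)$ is real and measurable with $|s|\le1$. An indicator function counts the atoms in a region, and $s=\mathrm{sign}\,x_1$ gives $N_R-N_L$. We define $\chi\perp\phi$ and $\sigma^2(s)$ by
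\be
Q\cH\chi=Qs\phi,\qquad \sigma^2(s)=2\langle s\phi,\chi\rangle .
\label{chi}
\ee

{\it Main result:} Fix $v$, the frequencies $\omega_\alpha$ and $t$, and let $N\to\infty$. Uniformly in $s$,
\be
\Var\,D_s=N_0T\left[\sigma^2(s)+O\big(N^{-1/24}\ln^6N\big)\right].
\label{main}
\ee
For each fixed $s$, the variable $(D_s-\langle D_s\rangle)/\sqrt{N_0T}$ converges in law to a centered Gaussian of variance $\sigma^2(s)$. Since $D_s$ is linear in $s$, the atom numbers in any finite family of regions are then jointly Gaussian in the limit.

{\it Conventions:} We write $A\lesssim B$ for $A\le CB$. Constants depend only on $v$, $\omega_\alpha$ and $t$, and $N$ is large. We use the integrable weight $q(x)=(1+|x|^2)^{-2}$.

{\it One-body modes:} The operator $h$ has real eigenfunctions $u_0=\phi,u_1,\dots$ in the Schwartz class, with energies $0=e_0<e_1\le\cdots$. These differ from the oscillator levels by $O(1)$. The heat kernel bound $e^{-\tau h}(x,x)\le e^{\mu\tau}(4\pi\tau)^{-3/2}$ gives
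\be
\sum_{e_j\le E}u_j(x)^2\lesssim(1+E)^{3/2}.
\label{weyl}
\ee
The functions $\chi$, $\nabla\chi$ and $\Delta\chi$ are bounded and decay faster than any power, uniformly in $s$ \cite{regularity}.

{\it Scattering state:} Let $f=1-w$ solve $-2\Delta f+Vf=0$ with $f\to1$ at infinity, and let $W=Vf$. Then $0\le w\le\min(1,a/|x|)$, with $w=a/|x|$ outside the range of $V$. Moreover $-2\Delta w=W$ and $\int W=g$ \cite{book}. For $1/N\ll\ell\le1$ we set $w_\ell(x)=w(x)\vartheta(x/\ell)$, where $0\le\vartheta\le1$ is smooth and radial, equals $1$ for $|x|\le1/2$ and vanishes for $|x|\ge1$. Differentiating and integrating by parts gives
\be
(-2\Delta+V)w_\ell=V-W_\ell,\qquad \int\big(2|\nabla w_\ell|^2+Vf^2\big)=g+O(a^2/\ell),
\label{scat}
\ee
where $W_\ell$ is supported in $|x|\le\ell$, $|W_\ell|\lesssim a/\ell^3$ and $\int W_\ell=g$. We shall often use $\int V\lesssim1/N$, $\int w_\ell\lesssim\ell^2/N$ and $\int w_\ell^2\lesssim\ell/N^2$.

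\section{Bounds on the fluctuations from the free energy}

We introduce the energy scales
\be
\Lambda=T\ln^2N,\qquad Y=N^{1/2}\ln^3N ,
\ee
so that $\Lambda^{3/2}\lesssim Y$ and $T\Lambda^{1/2}\lesssim Y$. The modes are split into three groups. The projector $P$ retains $u_0,\dots,u_{M-1}$, where $M$ will be fixed independently of $N$. The projector $L$ retains the other modes with $e_j\le6\Lambda$, and $L'$ those with $e_j>6\Lambda$. Thus $P^\perp=L+L'$.

With $a_0=\psi(\phi)$ and $n_0=a_0^\dagger a_0$, the departure from a GP condensate is measured by the positive operator
\begin{gather}
\cE=\dG\big(PQ+P^\perp qP^\perp+\Lambda L'\big)+\frac{(n_0-N_0)^2}{N}+\frac12\iint V(x-y)\,\Theta_{xy}^\dagger\Theta_{xy},
\\
\Theta_{xy}=\psi_x\psi_y-f(x-y)\phi(x)\phi(y)\,a_0^2 .
\end{gather}
The thermal cloud is spread over a large volume, so the weight $q$ counts only a small part of it.

Let $\cF[\rho]=\langle H\rangle_\rho-TS(\rho)$, and let $F$ be its minimum. We show in this section that, for every $N$-particle state $\rho$ and every $|\nu|\le1$,
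\be
\cF[\rho]-F\ \ge\ c\,\langle\cE\rangle_\rho+\nu\big[\langle\dG(P^\perp sP^\perp)\rangle_\rho-B_s\big]-C\nu^2T^2-CY ,
\label{stab}
\ee
where $c>0$ and the number $B_s$ does not depend on $\rho$. The comparison value for $F-\mu N$ is $E_0+\Omega(\kappa)$, with
\be
E_0=-\frac{\gamma N_0}{2}\int\phi^4,\qquad \Omega(k)=T\,\Tr\ln\big(1-e^{-\beta k}\big).
\ee
Here $\kappa$ acts on the range of $P^\perp$ and is diagonal in the $u_j$. Its eigenvalues are $e_j$ on $L$ and $\Lambda+e_j/N$ on $L'$. The modes in $L'$ contribute less than any power of $1/N$ to $\Omega(\kappa)$.

\subsection{Upper bound: a condensate with a single pair}

Take $\ell=N^{-1/2}$ in this subsection, and define
\be
k_0(x,y)=-N_0\,w_\ell(x-y)\phi(x)\phi(y),\qquad k=(L'\otimes L')k_0 ,
\ee
so that $\|k\|^2\le\|k_0\|^2\lesssim\ell$. Let $|n\rangle$ contain $n$ atoms in $\phi$. For $2\le n\le N$, let $\Psi_n$ be the normalized multiple of $|n\rangle+\frac12\iint k(x,y)\psi_x^\dagger\psi_y^\dagger|n-2\rangle$. Its diagonal and off-diagonal matrix elements add up to
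\be
\langle\Psi_n,(H-\mu n)\Psi_n\rangle=n\langle\phi,(h_1-\mu)\phi\rangle+\tfrac12\langle n\phi\otimes\phi+k,V(n\phi\otimes\phi+k)\rangle+\tfrac12\langle k,(h_1^x+h_1^y)k\rangle+O(1+N\ell).
\label{pair}
\ee

We may replace $k$ by $k_0$. Indeed, let $\Pi=1-L'$. All the projectors commute with $h+\mu\ge h_1$, so the one-body energy of $k_0-k$ is at most twice that of $(\Pi\otimes1)k_0$, computed with $h+\mu$. In the variable $x$ this energy is $O(\Lambda\ell)$. The same holds in $y$, because $\nabla_yk_0$ and $-\nabla_xk_0$ differ by a function of squared norm $O(\ell)$. The Sobolev inequality gives $V(x-y)\lesssim-\Delta_x$, so the interaction energy of $k_0-k$ is also $O(\Lambda\ell)=o(1)$. The two quadratic forms in (\ref{pair}) are $O(N)$ at $k_0$. By Cauchy-Schwarz, the replacement therefore costs $O(N^{1/2})$.

Writing $n=N_0+\delta$ and integrating by parts, these two forms become
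\be
\iint\Big[\tfrac12N_0^2\big(2|\nabla w_\ell|^2+Vf^2\big)+N_0\delta\,W\Big](x-y)\,\phi^2(x)\phi^2(y)+O(1+\delta^2/N).
\ee
Replacing $\phi^2(y)$ by $\phi^2(x)$ costs $O(\ln N)$. With (\ref{scat}) and $\langle\phi,(h_1-\mu)\phi\rangle=-\gamma\int\phi^4$, the terms linear in $\delta$ cancel, and
\be
\langle\Psi_n,(H-\mu n)\Psi_n\rangle\le E_0+C\big(N^{1/2}+\delta^2/N\big).
\ee

We now fill the modes with $0<e_j\le6\Lambda$ according to the ideal Bose distribution with energies $e_j$. Their total occupation $N_T$ has mean $Nt^3+O(T^2)$ and variance $O(N)$. We condition on $N_T\le N-2$, an event of probability $1-O(1/N)$, and put the remaining atoms in $\Psi_{N-N_T}$. The two parts use orthogonal modes. The resulting $N$-particle state thus has the entropy of the conditioned distribution, and the mean of $\delta^2/N$ is $O(N^{1/3})$.

By (\ref{weyl}), the mean thermal density is $O(T^{3/2})$ everywhere. The density of $\Psi_n$ is at most $N\phi^2(x)+\int|k(x,y)|^2dy$, for all $n$. Exchange terms are bounded by direct terms, so the interactions involving thermal atoms add $O(NT^{3/2}\int V)=O(N^{1/2})$. Using $h_1-\mu\le h$ for the thermal atoms, we obtain
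\be
F-\mu N\le E_0+\Omega(\kappa)+CY .
\label{upper}
\ee

\subsection{Lower bound: classical amplitudes for the lowest modes}

We use coherent states $|z\rangle$, $z\in\mathbb C^M$, for the modes in $P$, as in \cite{cnumber}. Write $\langle z|\rho|z\rangle=\wp(z)\rho_z$, where $\wp$ is a probability density and $\rho_z$ is a state of the remaining modes. Jensen's inequality for $-x\ln x$ gives the Berezin-Lieb bound
\be
S(\rho)\le-\int\wp\ln\wp+\int\wp\,S(\rho_z)\le C\ln N+\int\wp\,S(\rho_z),
\label{BL}
\ee
where we used $\int\wp|z|^2\le N+M$.

For a normally ordered operator $A$, the symbol $A(z)=\langle z|A|z\rangle$ follows from the substitution $\psi_x\to\Phi(x)+b_x$. Here $\Phi=\sum_{j<M}z_ju_j$, and $b$ is the field of the modes in $P^\perp$. The average $\int\wp\,\Tr[\rho_zA(z)]$ differs from $\langle A\rangle_\rho$ by contractions over $P$. For $H$, $\cE$ and the number operator $\cN$ these are $O(1)$, because a two-body term contracts to a one-body operator of norm $O(1/N)$.

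We claim that $M$ can be chosen so that $e_M\ge8$ and, for all $z$,
\be
H(z)-\mu\cN(z)\ge E_0+c\,\cE(z)+\dG(\kappa-R_z)-CY-C\,\frac{|z|^4}{N}\,1_{|z|^2>2N},
\label{symbol}
\ee
with an operator $R_z$ such that
\be
0\le R_z\le\kappa/4,\qquad \Tr(\kappa^{-1}R_z)\lesssim\Lambda^{1/2}.
\label{R}
\ee
In the proof, $C_0$ denotes constants that are also independent of $M$.

{\it Moderate amplitudes:} Suppose that $|z|^2\le2N$ and $\langle\Phi,h_1\Phi\rangle\le(2\mu+3)N$. We complete the square in the interaction, following \cite{square}. This gives the identity
\be
H(z)-\mu\cN(z)=\langle\Phi,(h_1-\mu)\Phi\rangle+\frac12\iint W(1+w)\,|\Phi(x)|^2|\Phi(y)|^2+\Sigma+b(J)+b^\dagger(J)+\dG\big(P^\perp(h-\gamma\phi^2)P^\perp\big)+\mathcal K ,
\label{identity}
\ee
where $|A|^2=A^\dagger A$ and
\begin{align}
\Sigma&=\frac12\iint V\,\big|(\Phi(x)+b_x)(\Phi(y)+b_y)-f\,\Phi(x)\Phi(y)\big|^2, &
J&=(W*|\Phi|^2-\gamma\phi^2)\Phi, \nonumber\\
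\mathcal K&=\frac12\iint\big(\bar K(x,y)\,b_xb_y+\mathrm{h.c.}\big), &
K(x,y)&=\Phi(x)W(x-y)\Phi(y).
\end{align}
Since $\|\Phi\|_\infty^2\lesssim N$, we have $KK^\dagger\lesssim g|\Phi|^2$ as operators.

The part of $\mathcal K$ with both atoms in $L$ is bounded by Cauchy-Schwarz, using $W\ge0$. By (\ref{weyl}), it is at least
\be
-\dG(Lg|\Phi|^2L)-\tfrac12\Tr(Lg|\Phi|^2)\ \ge\ -\dG(Lg|\Phi|^2L)-CY .
\ee
The rest of $\mathcal K$ is $\frac12\sum_{j\in L'}[b(K_j)b(u_j)+\mathrm{h.c.}]$, with $K_j=(2L+L')Ku_j$. On $L'$ we write $e_j=\kappa_j+2\Lambda+r_j$, where $r_j\ge e_j/3$. Expanding $r_j|b(u_j)+b^\dagger(K_j)/2r_j|^2\ge0$ gives
\be
\sum_{j\in L'}\Big\{r_jb^\dagger(u_j)b(u_j)+\tfrac12\big[b(K_j)b(u_j)+\mathrm{h.c.}\big]\Big\}\ge-\sum_{j\in L'}\frac{b^\dagger(K_j)b(K_j)+\|K_j\|^2}{4r_j}.
\label{sq2}
\ee
The operator sum on the right is bounded by
\be
\frac{C}{\Lambda}\,\dG\big[(2L+L')\,g|\Phi|^2\,(2L+L')\big]\le\dG(Lg|\Phi|^2L+L').
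\ee
For the scalar sum we use
\be
\|K_j\|^2\le\|Ku_j\|^2+3\|LKu_j\|^2,\qquad \frac1{r_j}\le\frac{1+C/N}{e_j+\mu}+\frac{C\Lambda}{(e_j+\mu)^2}.
\ee
By (\ref{weyl}), the term with $LKu_j$ contributes $O(\Lambda^{1/2})$, and the last term contributes $O(\Lambda)$. The main term is estimated with $h+\mu\ge-\Delta$:
\be
\sum_j\frac{\|Ku_j\|^2}{e_j+\mu}\le\iiint|\Phi(y)|^2\,\frac{|\Phi(x)\Phi(x')|\,W(x-y)W(x'-y)}{4\pi|x-x'|}\le2\iint Ww\,|\Phi(x)|^2|\Phi(y)|^2 .
\ee
The last step uses $2|\Phi(x)\Phi(x')|\le|\Phi(x)|^2+|\Phi(x')|^2$ and $(-\Delta)^{-1}W=2w$. The right-hand side is $O(N)$. Up to $O(Y)$, the scalar sum in (\ref{sq2}) thus removes at most the term $Ww$ from (\ref{identity}).

Replacing $W$ by $g\delta$ costs $O(1)$. The scalar terms that remain then form the GP functional,
\be
\langle\Phi,(h_1-\mu)\Phi\rangle+\frac g2\int|\Phi|^4=E_0+\mathcal G,\qquad \mathcal G=\langle\Phi,h\Phi\rangle+\frac g2\big\||\Phi|^2-N_0\phi^2\big\|_2^2 .
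\ee
Write $\Phi=z_0\phi+\Phi'$. The gap $e_1$ gives $\|\Phi'\|_{H^1}^2\le C_0\langle\Phi,h\Phi\rangle$. By the Sobolev inequality, $|\Phi|^2-|z_0|^2\phi^2$ has $L^2$ and $L^3$ norms at most $C_0(N\langle\Phi,h\Phi\rangle)^{1/2}$. Together with $\|\Phi\|_6\le C_0N^{1/2}$, this gives
\be
\|\Phi'\|_2^2+\frac{(|z_0|^2-N_0)^2}{N}\le C_0\,\mathcal G,\qquad \|J\|_2^2\le C_0\,\mathcal G+C .
\label{coer}
\ee
Let $\hat J$ be the unit vector along $P^\perp J$ (or zero if $P^\perp J=0$). Then
\be
b(J)+b^\dagger(J)\ge-\frac{8}{e_M}\|J\|^2-\frac{e_M}{8}\,b^\dagger(\hat J)b(\hat J).
\label{lin}
\ee
For large $M$ the first term uses at most $\mathcal G/2+C$.

We set aside $\dG(P^\perp qP^\perp+\Lambda L')$ for $\cE(z)$, and we use $P^\perp(\gamma\phi^2+q)P^\perp\le2L(\gamma\phi^2+q)L+CL'$. All bounded multiples of $L'$ are absorbed by the second $\Lambda L'$ that was split off above. The remaining one-body operator is at least $\kappa-R_z$, with
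\be
R_z=Lv_zL+\frac{e_M}{8}|\hat J\rangle\langle\hat J|,\qquad v_z=2\big(\gamma\phi^2+q+g|\Phi|^2\big).
\ee
Both $\|v_z\|_1$ and $\|v_z\|_3$ are at most $C_0$. For $u$ in the range of $L$,
\be
\int v_z|u|^2\le\|v_z\|_3\|u\|_2\|u\|_6\le C_0\,e_M^{-1/2}\langle u,hu\rangle .
\ee
This proves the first bound in (\ref{R}) for large $M$, and the second follows from (\ref{weyl}). Finally, the symbol of the $\Theta$ term of $\cE$ is at most $2\Sigma+C\|\Phi'\|_2^2$. By (\ref{coer}), the part of $\cE(z)$ that was not set aside is at most $C(\Sigma+\mathcal G+1)$. This proves (\ref{symbol}) for moderate amplitudes.

{\it Large amplitudes:} For all other $z$ we leave the positive interaction symbol $\mathcal V(z)$ unexpanded. The linear term now has $J=-\gamma\phi^2\Phi$, and the first term in (\ref{lin}) is at least $-|z|^2$ for large $M$. We proceed as before with $v_z=2(\gamma\phi^2+q)$. Besides $\dG(\kappa-R_z)$ and the terms set aside, we are left with
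\be
\mathcal V(z)+\langle\Phi,h_1\Phi\rangle-(\mu+1)|z|^2\ \ge\ \mathcal V(z)+N-C\,\frac{|z|^4}{N}\,1_{|z|^2>2N}.
\ee
The rest of $\cE(z)$ is at most $C[\mathcal V(z)+N+|z|^4/N]$, and $E_0<0$. Hence (\ref{symbol}) holds here too.

{\it Averaging:} If the modes in $P$ contain $n\le N$ atoms, then $|z|^2$ has a gamma distribution with mean $n+M$. The last term of (\ref{symbol}) therefore has an exponentially small average. For each $z$, the Gibbs variational principle gives $\Tr[\rho_z\dG(k)]-TS(\rho_z)\ge\Omega(k)$. We apply it to $k=\kappa-\nu P^\perp sP^\perp-R_z\ge5\kappa/8$.

Let $n_B(e)=1/(e^{\beta e}-1)\le T/e$. Switching on $R_z$ lowers $\Omega$ by at most $2T\,\Tr(\kappa^{-1}R_z)\lesssim Y$. At $R_z=0$, second order perturbation theory and the convexity of $|n_B'|$ give $|\partial_\nu^2\Omega|\le\Tr|n_B'(k)|\lesssim T^2$. Hence
\be
\Omega(k)\ge\Omega(\kappa)-\nu B_s-C\nu^2T^2-CY,\qquad B_s=\Tr\big[P^\perp sP^\perp n_B(\kappa)\big].
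\ee
Together with (\ref{upper}), (\ref{BL}) and (\ref{symbol}), this proves (\ref{stab}).

\subsection{Application to a weakly biased trap}

Suppose that $\cF[\rho]-F\lesssim X$, with $Y\le X\lesssim N^{2/3}$. We take $\nu=0$ in (\ref{stab}), and then $\nu$ equal to a small multiple of $\pm X^{1/2}N^{-1/3}$. This gives
\be
\langle\cE\rangle_\rho\lesssim X,\qquad \big|\langle\dG(QsQ)\rangle_\rho-B_s\big|\lesssim N^{1/3}X^{1/2}.
\label{cons}
\ee
We could replace $P^\perp$ by $Q$ because $|u\rangle\langle u|\le\|u/\sqrt q\|^2q$ for any $u$. Applied to $u=su_j$ with $j<M$, this bounds the difference by $C\cE$.

Let $\rho_\lambda$ be the Gibbs state of $H_\lambda=H-\lambda D_s$, with $|\lambda|\lesssim N^{-1/3}$. Its variational principle gives $\cF[\rho_\lambda]-F\le\lambda(\langle D_s\rangle_\lambda-\langle D_s\rangle_0)$, so we can start with $X=N^{2/3}$. With $\delta\psi_x=\psi_x-\phi(x)a_0$ we have
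\be
D_s=\langle\phi,s\phi\rangle\,n_0+\big[a_0^\dagger\,\delta\psi(s\phi)+\mathrm{h.c.}\big]+\dG(QsQ).
\label{split}
\ee
Equation (\ref{cons}) then gives $|\langle D_s\rangle_\lambda-\langle D_s\rangle_0|\lesssim(NX)^{1/2}=N^{5/6}$. We may therefore use (\ref{cons}) again, now with $X=Y$.

Write $\|A\|_\lambda=\langle A^\dagger A\rangle_\lambda^{1/2}$ and $\cN_q=\int q\,\delta\psi^\dagger\delta\psi$. We have obtained
\be
\langle\cN_q\rangle_\lambda+\frac{\|n_0-N_0\|_\lambda^2}{N}+\iint V\|\Theta_{xy}\|_\lambda^2+\Lambda\langle\dG(L')\rangle_\lambda\lesssim Y,\qquad \iint V\|\psi_x\psi_y\|_\lambda^2\lesssim N .
\label{apriori}
\ee
The second bound in (\ref{cons}) holds for any test function, in particular for the constant $1$. It shows that $\langle\dG(QsQ)\rangle_\lambda$ and $\delta n=\langle n_0\rangle_\lambda-N_0$ are independent of $\lambda$ up to $O(N^{1/3}Y^{1/2})$.

\section{Static response of the condensate}

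The bounds (\ref{apriori}) determine the middle term of (\ref{split}) only to within $(NY)^{1/2}$, which exceeds the expected fluctuation $N^{2/3}$. We now reduce the error to
\be
Y'=N^{3/8}Y^{1/2}=N^{5/8}\ln^{3/2}N\ll N^{2/3}.
\ee
We use the fact that $\langle[A,H_\lambda]\rangle_\lambda=0$ for two operators $A$. For fixed $N$, both are bounded and have bounded commutators with $H_\lambda$.

All averages in this section refer to $\rho_\lambda$. They are real, because $H_\lambda$ is real. Define $m(u)=\langle a_0^\dagger\,\delta\psi(u)\rangle$. For real $u$ with $\|u/\sqrt q\|\lesssim1$, Cauchy-Schwarz and (\ref{apriori}) give
\be
\|\delta\psi(u)\|_\lambda^2\lesssim Y,\qquad |m(u)|\lesssim(NY)^{1/2},\qquad \langle a_0^{\dagger2}a_0\,\delta\psi(u)\rangle=N_0\,m(u)+O(NY).
\label{rule}
\ee

\subsection{One-body equation}

Let $h_\lambda=h_1-\lambda s$ and $I(u)=\iint V(x-y)\,u(x)\,\psi_y^\dagger\psi_y\psi_x$. The choice $A=a_0^\dagger\psi(\chi)$ gives
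\be
\langle a_0^\dagger\psi(h_\lambda\chi)\rangle-\langle\psi^\dagger(h_\lambda\phi)\psi(\chi)\rangle+\langle a_0^\dagger I(\chi)\rangle-\langle\psi^\dagger(\chi)I(\phi)\rangle=0 .
\label{one}
\ee
Put $c_\chi=\int\chi\phi^3$, so that $\langle\phi,h_1\chi\rangle=-\gamma c_\chi$. Since $|\lambda|(NY)^{1/2}\lesssim Y$, the first two averages are
\begin{align}
\langle a_0^\dagger\psi(h_\lambda\chi)\rangle&=m(h_1\chi)-\gamma c_\chi(N_0+\delta n)-\lambda N_0\langle s\phi,\chi\rangle+O(Y),\label{t1}\\
\langle\psi^\dagger(h_\lambda\phi)\psi(\chi)\rangle&=\langle\phi,h_1\phi\rangle\,m(\chi)+O(Y).\label{t2}
\end{align}

In the fourth average we insert $\psi_x\psi_y=f\phi(x)\phi(y)a_0^2+\Theta_{xy}$. The $\Theta$ term is at most
\be
\Big(\iint V\phi^2(x)\,\|\psi_y\psi(\chi)\|_\lambda^2\Big)^{1/2}\Big(\iint V\|\Theta_{xy}\|_\lambda^2\Big)^{1/2}\lesssim Y .
\label{theta}
\ee
The other term is $\langle\psi^\dagger(\chi)\psi^\dagger(u)a_0^2\rangle$, with $u=\phi\,(W*\phi^2)$. The component $Qu$ contributes at most $\|\psi(\chi)\|_\lambda\|\delta\psi^\dagger(u)a_0^2\|_\lambda\lesssim Y$. The component along $\phi$ is evaluated with (\ref{rule}). Hence
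\be
\langle\psi^\dagger(\chi)I(\phi)\rangle=\gamma\,m(\chi)\int\phi^4+O(Y).
\label{t4}
\ee

In the third average we write $\psi_y^\dagger=\phi(y)a_0^\dagger+\delta\psi_y^\dagger$. In the $\delta\psi_y^\dagger$ part we make the same insertion. The estimate (\ref{theta}) still holds, because $\iint V\chi^2(x)\|\delta\psi_ya_0\|_\lambda^2\lesssim Y$. By (\ref{rule}), this part equals $\gamma\,m(\phi^2\chi)+O(Y)$.

For the part with $\phi(y)a_0^\dagger$, let $p=\chi\phi$, $\bar x=(x+y)/2$ and $\mathcal A[\xi]=\iint\xi(x,y)\psi_x\psi_y$. Within the range of $V$ we have $|\chi(x)\phi(y)-p(\bar x)|\lesssim q(x)/N$. By (\ref{apriori}), replacing $\chi(x)\phi(y)$ by $p(\bar x)$ costs $O(1)$. Thus
\be
\langle a_0^\dagger I(\chi)\rangle=\gamma\,m(\phi^2\chi)+\langle a_0^{\dagger2}\mathcal A[Vp(\bar x)]\rangle+O(Y).
\label{t3}
\ee

\subsection{Two-body equation and emergence of the scattering length}

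Inserting $\Theta$ in the last average of (\ref{t3}) would give an error $(NY)^{1/2}$. We instead test the two-body equation against the scattering state, an idea that goes back to the derivation of the time-dependent GP equation \cite{ESY}. Take $\ell=N^{-1/4}$ and $\xi(x,y)=w_\ell(x-y)p(\bar x)$. In relative and center-of-mass coordinates, (\ref{scat}) gives
\be
(h_\lambda^x+h_\lambda^y+V)\,\xi=(V-W_\ell)\,p(\bar x)+\xi',\qquad |\xi|+|\xi'|\lesssim w_\ell(x-y)\,q(x)q(y).
\ee
The choice $A=a_0^{\dagger2}\mathcal A[\xi]$ then yields
\be
\langle a_0^{\dagger2}\mathcal A[(V-W_\ell)p(\bar x)]\rangle=-\langle a_0^{\dagger2}\mathcal A[\xi']\rangle+\langle[a_0^2,H_\lambda]^\dagger\mathcal A[\xi]\rangle-2\iint V(x-y)\,\langle a_0^{\dagger2}\psi_y^\dagger\,\psi(\xi_x)\,\psi_y\psi_x\rangle ,
\label{two}
\ee
where $\xi_x=\xi(x,\cdot)$. We show that the right-hand side is $O(Y')$.

Splitting $\psi(\xi_x)$ into its condensate and non-condensed parts gives, on states with at most $N$ atoms,
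\be
\psi^\dagger(\xi_x)\psi(\xi_x)\le\psi(\xi_x)\psi^\dagger(\xi_x)\lesssim\frac{q^2(x)}{N^2}\big[N\ell^4+\ell(\cN_q+1)\big],
\label{xi}
\ee
and the same holds for $\xi'$. We also have $\int\psi_x^\dagger\cN_q\psi_x=(\cN-1)\cN_q$. From $\|\mathcal A[\xi]\|_\lambda\le\int dx\,\|\psi(\xi_x)\psi_x\|_\lambda$ and Cauchy-Schwarz in $x$, we obtain
\be
N\|\mathcal A[\xi]\|_\lambda+N\|\mathcal A[\xi']\|_\lambda\lesssim N\ell^2+(N\ell Y)^{1/2}\lesssim Y'.
\ee
This bounds the first term on the right of (\ref{two}). It also bounds the second, because
\be
[a_0^2,H_\lambda]=2a_0\psi(h_\lambda\phi)+\mathcal A[V\phi\otimes\phi]+2I(\phi)a_0
\ee
has norm $\|\cdot\|_\lambda$ of order $N$. To see this, use the last bound in (\ref{apriori}) and the inequality $\|I(\phi)\Psi\|^2\lesssim\iint V\|\psi_x\psi_y\Psi\|^2$. The latter holds for vectors with at most $N$ atoms, by duality and Cauchy-Schwarz. The three-body term in (\ref{two}) is at most
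\be
2\Big(\iint V\|\psi_x\psi_y\|_\lambda^2\Big)^{1/2}\Big(\iint V\|\psi^\dagger(\xi_x)\psi_ya_0^2\|_\lambda^2\Big)^{1/2}\lesssim N^{1/2}\big(N\ell^4+\ell Y\big)^{1/2}\lesssim Y',
\ee
again by (\ref{xi}).

We can thus replace $V$ by the soft potential $W_\ell$ in (\ref{t3}). We expand $\langle a_0^{\dagger2}\mathcal A[W_\ell\,p(\bar x)]\rangle$ in powers of $\delta\psi$.

{\it No factor $\delta\psi$:} We have $\phi(x)\phi(y)=\phi^2(\bar x)+O(\ell^2)$ and $\langle n_0(n_0-1)\rangle=N_0^2+2N_0\delta n+O(NY)$. The contribution is $\gamma c_\chi(N_0+2\delta n)+O(Y+N\ell^2)$.

{\it One factor $\delta\psi$:} We have $\int W_\ell(x-y)p(\bar x)\phi(x)\,dx=g\,\phi^2(y)\chi(y)+O(g\ell q(y))$. By (\ref{rule}), the contribution is $2\gamma\,m(\phi^2\chi)+O(Y+\ell\sqrt{NY})$.

{\it Two factors $\delta\psi$:} Let $\eta_x(y)=W_\ell(x-y)p(\bar x)$. The contribution is at most
\be
\langle\cN_q\rangle^{1/2}\Big(\int\frac{dx}{q(x)}\,\|\delta\psi^\dagger(\eta_x)a_0^2\|_\lambda^2\Big)^{1/2}\lesssim Y^{1/2}N\big(\|W_\ell\|_1^2\,Y+\|W_\ell\|_2^2\big)^{1/2}\lesssim Y^{1/2}(Y+\ell^{-3})^{1/2}\lesssim Y'.
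\ee

Altogether $\langle a_0^\dagger I(\chi)\rangle=3\gamma\,m(\phi^2\chi)+\gamma c_\chi(N_0+2\delta n)+O(Y')$. We insert this and (\ref{t1}), (\ref{t2}), (\ref{t4}) into (\ref{one}). The terms $\gamma c_\chi N_0$ cancel, and $\langle\phi,h_1\phi\rangle+\gamma\int\phi^4=\mu$. What remains is the linearized GP equation
\be
m(\cH\chi)+\gamma c_\chi\,\delta n=\lambda N_0\langle s\phi,\chi\rangle+O(Y').
\ee
By (\ref{chi}), $m(\cH\chi)=m(s\phi)$. We subtract the same equation at $\lambda=0$. The quantity $\delta n$ and the outer terms of (\ref{split}) depend on $\lambda$ only through $O(Y')$. Hence, uniformly in $s$ and for $|\lambda|\lesssim N^{-1/3}$,
\be
\langle D_s\rangle_\lambda-\langle D_s\rangle_0=\lambda N_0\,\sigma^2(s)+O(Y').
\label{response}
\ee

\section{From the response to the counting statistics}

The Feynman-Kac formula represents $e^{-\beta H}/Z$ by a probability measure $\mathbb E$ on paths that close up to a permutation \cite{Ginibre}. The value $D_s(\tau)$ at imaginary time $\tau$ is a stationary periodic process, and $D_s(0)$ has the law of the quantum measurement. The partition function of $H_\lambda$ is $Z\,\mathbb E\,e^{\beta\lambda\bar D_s}$, where $\bar D_s=\beta^{-1}\int_0^\beta D_s(\tau)d\tau$. We first find the law of $\bar D_s$ and then compare it with $D_s(0)$.

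\subsection{The time-averaged signal}

Let $\Xi=(\bar D_s-\langle D_s\rangle)/\sqrt{N_0T}$. We integrate (\ref{response}) up to $\lambda=\theta\sqrt{T/N_0}$. For real $|\theta|\le2$ this gives
\be
\ln\mathbb E\,e^{\theta\Xi}=\tfrac12\theta^2\sigma^2(s)+O(\varepsilon),\qquad \varepsilon=N^{-1/24}\ln^{3/2}N .
\ee
Convergence of Laplace transforms on an interval implies that $\Xi$ converges in law to the Gaussian of variance $\sigma^2(s)$.

For the variance, consider the entire function $\mathbb E\,e^{\theta\Xi}-e^{\theta^2\sigma^2/2}$. It is $O(1)$ on the disc $|\theta|\le2$ and $O(\varepsilon)$ on $[-1,1]$. Its Taylor polynomial of degree $n=\lceil\log_2N\rceil$ is therefore also $O(\varepsilon)$ on $[-1,1]$. Markov's polynomial inequality bounds the second derivative at zero by $Cn^4\varepsilon$. Thus
\be
\mathbb E\,\Xi^2=\sigma^2(s)+O(\varepsilon\ln^4N).
\label{varbar}
\ee

\subsection{Quantum corrections}

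By stationarity, $\mathbb E[D_s(0)\bar D_s]=\mathbb E\bar D_s^2$, so that
\be
[s]^2\equiv\mathbb E\big(D_s(0)-\bar D_s\big)^2=\Var\,D_s-\Var\,\bar D_s\le\langle D_s^2\rangle .
\label{pyth}
\ee
The map $s\mapsto[s]$ is a seminorm. For smooth $s$, the spectral representation and $x\coth x\le1+x^2/3$ give the standard bound \cite{DLS}
\be
[s]^2\le\frac{\beta}{12}\langle[D_s,[H,D_s]]\rangle=\frac\beta6\langle\dG(|\nabla s|^2)\rangle .
\ee
For general $s$ we write $s=s_<+s_>$. Here $s_<$ is the convolution of $s$ with a Schwartz function of width $N^{-1/4}$ whose Fourier transform equals $1$ for wave numbers up to $N^{1/4}$. Then $|\nabla s_<|\lesssim N^{1/4}$, and $[s_<]^2\lesssim N^{7/6}$.

The bounded function $s_>$ has no matrix elements between momenta below $N^{1/4}/2$. With $\Pi=1-L'$, we have $\|\Delta^3\Pi\|\lesssim\|(h+1)^3\Pi\|\lesssim\Lambda^3$. It follows that $\|\Pi s_>\Pi\|\lesssim N^{-3/2}\Lambda^3$, and $\|\dG(\Pi s_>\Pi)\|\lesssim N^{1/2}\ln^6N$.

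The remainder is $s_>L'+L's_>\Pi$. For any bounded one-body operator $A$, Cauchy-Schwarz in the particle label gives $\|\dG(AL')\|_0^2\le N\|A\|^2\langle\dG(L')\rangle$. The adjoint obeys the same bound with an extra $N\|A\|^2$ from the commutator. By (\ref{apriori}), $\langle D_{s_>}^2\rangle\lesssim NY/\Lambda$. Hence
\be
[s]^2\lesssim N^{7/6}\ln N\ll N_0T .
\ee
Thus $D_s(0)$ and $\bar D_s$ have the same limit law on the scale $\sqrt{N_0T}$. Equations (\ref{varbar}) and (\ref{pyth}) give (\ref{main}), which completes the proof of the main result.

\section{Two halves of the trap and Thomas-Fermi limit}

For $s=\mathrm{sign}\,x_1$, parity gives $\chi=\cH^{-1}s\phi$. Equation (\ref{main}) becomes
\be
\Var(N_L-N_R)=2N_0T\,\langle s\phi,\cH^{-1}s\phi\rangle\,\big[1+O(N^{-1/24}\ln^6N)\big],
\label{halves}
\ee
whose leading term is the classical field expression of \cite{SCL}. The kernel of $\cH^{-1}$ is strictly positive, so
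\be
\sigma^2<2\langle\phi,\cH^{-1}\phi\rangle=\frac{1}{\gamma\,\partial_\gamma\mu}.
\ee
The equality follows by differentiating the GP equation and using $\cH\phi=2\gamma\phi^3$. The estimate $T/(\partial\mu/\partial N_0)$ of \cite{SCL} for the variance is therefore a strict upper bound on the leading term, at every coupling. We now show that it is attained as $\gamma\to\infty$.

{\it Upper bound:} Applying $x\cdot\nabla$ to the GP equation gives $\cH(\phi+x\cdot\nabla\phi)=(2\mu-4U)\phi$. The positive function $\eta=2\phi\,\cH^{-1}\phi$ therefore satisfies $\int\eta\,(4U-2\mu)=1$. It also satisfies $\int\eta\,\gamma\phi^2=1$, so that
\be
\int\eta\,\big(4U+4\gamma\phi^2-2\mu\big)=5 .
\ee
Since $U+\gamma\phi^2\ge\mu-C\sqrt\mu$, with $C$ independent of $\gamma$ \cite{pointwise}, we obtain $\sigma^2\le\int\eta\le5/(2\mu-4C\sqrt\mu)$ for large $\gamma$.

{\it Lower bound:} For any real test function $u$,
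\be
\sigma^2\ge4\langle s\phi,\phi u\rangle-2\langle\phi u,\cH\phi u\rangle=\int\big(4s\phi^2u-2\phi^2|\nabla u|^2-4\gamma\phi^4u^2\big).
\ee
As $\gamma\to\infty$, the profile $\gamma\phi^2(\sqrt\mu\,y)/\mu$ converges in $L^2$ to $n(y)=[1-U(y)]_+$, and $\gamma\mu^{-5/2}\to\int n$ \cite{LSY}. This integral equals $\frac25|\mathcal O|$, where $\mathcal O$ is the ellipsoid $U<1$. We take $u(x)=\tilde u(x/\sqrt\mu)/\mu$, with $\tilde u$ smooth and compactly supported in $\mathcal O$. The gradient term drops out, and
\be
\liminf_{\gamma\to\infty}\mu\sigma^2\ge\frac{5}{2|\mathcal O|}\int_{\mathcal O}\big(4sn\tilde u-4n^2\tilde u^2\big).
\ee
Letting $n\tilde u\to s/2$ in $L^2(\mathcal O)$ gives $5/2$.

Hence $\mu\sigma^2\to5/2$. Let $\mu_N$ be the Thomas-Fermi chemical potential of a pure condensate of $N$ atoms, so that $\mu/\mu_N\to(1-t^3)^{2/5}$. We conclude that
\be
\lim_{Na\to\infty}\ \lim_{N\to\infty}\ \frac{\mu_N}{NT_c}\,\Var(N_L-N_R)=\frac52\,t\,(1-t^3)^{3/5},
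\ee
where the inner limit is taken at fixed $Na$. The right-hand side is largest at $t=(5/14)^{1/3}\simeq0.709$, where it is about $1.36$. These are the values predicted in \cite{SCL}.

\section{Conclusion}

We have derived the counting statistics of a dilute trapped Bose gas at $0<T/T_c<1$ from its many-body Hamiltonian, in the GP limit. The atom numbers in arbitrary regions are jointly Gaussian, with a covariance of order $N^{4/3}$ that depends on the potential only through the scattering length. At this order the thermal cloud enters only through $N_0$. The response comes entirely from the middle term of (\ref{split}), which is the interference term identified in \cite{SCL}.

The error exponent $1/24$ is not claimed to be optimal, and the terms of order $N$, such as the shot noise, are below our resolution. The proof does not cover hard cores or the critical region. It also leaves open the joint limit in which $Na$ grows so fast that $\mu$ stays comparable to $T$, where the thermal cloud should contribute at leading order.

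\begin{thebibliography}{99}
\bibitem{regularity} Since $\cH\ge e_1$ as a form on the range of $Q$, we have $\|\chi\|\le1/e_1$. Also $\cH\chi=(s+c_s)\phi$, where the constant $c_s=2\gamma\int\chi\phi^3-\int s\phi^2$ is bounded uniformly in $s$. Hence $\chi$ is bounded in $H^2\subset L^\infty$. Outside a fixed ball, the maximum principle bounds $|\chi|$ by $Ce^{-|x|}$. The equation and interior elliptic estimates then give the decay of $\Delta\chi$ and $\nabla\chi$.
\bibitem{pointwise} It suffices to consider a point $x_0$ with $U(x_0)\le\mu$. Let $\varphi$ be the Dirichlet ground state of the unit ball centered at $x_0$, with eigenvalue $\pi^2$ and maximum at $x_0$. The ratio $\phi/\varphi$ is minimal at an interior point $x_*$. There $-\Delta\phi/\phi\le\pi^2$, that is $\gamma\phi^2(x_*)\ge\mu-U(x_*)-\pi^2$. The claim follows from $\phi(x_0)\ge\phi(x_*)$ and $U(x_*)\le U(x_0)+C\sqrt\mu$.
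\end{thebibliography}

\end{document}
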